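\documentclass[a4paper]{amsart}
\usepackage[totalwidth=14cm,totalheight=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\puct}{\mathfrak p}
\newcommand{\II}{I\!I}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\re}{\operatorname{Re}}
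\newcommand{\Div}{\operatorname{div}}
\newcommand{\da}{\,\mathrm{dA}}

\begin{document}

\title[The big bang of space-times with particles]{On the big bang of space-times with particles and the Teichm\"uller flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mess classified the three-dimensional space-times of constant curvature with a closed Cauchy surface by data which can be read at their initial singularity. We prove a counterpart of this classification for generic space-times with particles. The genus, the cone angles in $(0,2\pi)$ and the cosmological constant are arbitrary, and no convexity is assumed. Almost every initial datum of constant mean curvature evolves without collisions down to a big bang, where it is asymptotic to a unique orbit of the Teichm\"uller flow. Almost every orbit arises from exactly one space-time, and the correspondence sends the Liouville measure to the Masur--Veech measure.

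We deduce that the generic big bang is chaotic, that the lengths of curves converge to those of a real tree, and that Mess' description of the holonomy holds for all masses, with the horocycle flow in place of earthquakes. In the Anti-de Sitter case we obtain a measure-preserving scattering map from the big bang to the big crunch.
\end{abstract}

\maketitle

\section{Introduction}

The work of Mess \cite{Mess} turned gravity in dimension three into a chapter of Teichm\"uller theory. An expanding flat space-time over a closed surface of genus at least two is encoded by a hyperbolic metric and a measured lamination. The lamination is dual to a real tree, the initial singularity, and the translation part of the holonomy is the infinitesimal earthquake along it. The same data encode an Anti-de Sitter space-time, whose holonomy is given by the left and the right earthquake.

The simplest matter one can add consists of particles, that is, cone singularities of angles $\theta_i\in(0,2\pi)$ along time-like lines. For angles less than $\pi$, Bonsante and Schlenker \cite{BoSc} extended Mess' theory to convex Anti-de Sitter space-times. Bonsante and Seppi \cite{BS} allowed all angles, and used Codazzi tensors to classify the flat space-times which contain a uniformly convex Cauchy surface. They showed by examples that this hypothesis is restrictive. It also forces
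\[
\chi:=\chi(S)+\sum_i\beta_i\,,\qquad \beta_i=\frac{\theta_i}{2\pi}-1\,,
\]
to be negative. They suggested that the initial singularity is still a real tree when the angles are less than $\pi$.

Light particles, however, have angles close to $2\pi$. In this regime there is in general no convexity near the singularity, and for $\chi\geq0$ there is no hyperbolic metric at all. In numerical experiments, 't Hooft \cite{tH1} found that such closed universes go through an infinite cascade of transitions near a big bang or a big crunch. He then asked for asymptotic states at these singularities and for a scattering matrix between them \cite{tH2}. His question concerns the quantum theory, but it makes sense classically.

The aim of this paper is to identify the classical asymptotic states, and to show that they classify almost all solutions.

\subsection*{The phase space}
Fix a closed oriented surface $S$ of genus $\mathsf g$, a set $\puct=\{p_1,\dots,p_n\}\subset S$ with $d:=3\mathsf g-3+n\geq1$, angles $\theta_i\in(0,2\pi)$, and the curvature $\Lambda\in\{-1,0,1\}$ of the space-time. Let $\cQ$ be the cotangent bundle of the Teichm\"uller space $\cT(S,\puct)$ minus its zero section. Its points are non-zero quadratic differentials with at worst simple poles at $\puct$. It carries the Liouville measure $m$ and an action of the pure mapping class group $\Mod$.

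Following Moncrief \cite{Mon}, we use the mean curvature $H$ as time. It ranges in the interval $\cH$, equal to $\R$, $(0,\infty)$, $(1,\infty)$ for $\Lambda=-1,0,1$ respectively, and the big bang is at $H=+\infty$. A Cauchy surface of constant mean curvature (CMC) has second fundamental form $\II=HI-\re q$ for a quadratic differential $q$. Every $(q,H)\in\cQ\times\cH$ occurs, and the Einstein equation becomes a time-dependent Hamiltonian system on $\cQ$ (Proposition \ref{pr:flow}).

We denote by $\cS$ the set of its maximal solutions. These are marked globally hyperbolic space-times with particles, foliated by CMC surfaces. Taking the datum at a given $H$ provides charts on $\cS$ with values in $\cQ$. The changes of charts preserve $m$, so $\cS$ inherits a measure, still called $m$.

Particles with large angles may collide, so one should not expect every solution to be global. Our first result is that almost all of them are.

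\begin{restatable}{thmx}{thmA}\label{thm:A}
For almost every $M\in\cS$, the CMC foliation is defined for all $H\in\cH$.
\end{restatable}

\subsection*{The big bang}
The group $\mathrm{SL}(2,\R)$ acts on $\cQ$ through the flat coordinates $x+iy$ of a differential. We will use the Teichm\"uller flow and the horocycle flow
\[
\varphi_t(x,y)=(e^tx,e^{-t}y)\,,\qquad h_\lambda(x,y)=(x,\,y+\lambda x/2)\,.
\]
Let $\cQ^0\subset\cQ$ be the principal stratum, $\ell(q)$ the length of the shortest saddle connection, and $\dist$ the complete distance on $\cQ^0$ defined by Avila, Gou\"ezel and Yoccoz \cite{AGY}. The asymptotic states will be the elements of
\[
\cD=\{q\in\cQ^0:\ e^t\ell(\varphi_tq)/t\to\infty\text{ as }t\to+\infty\}\,.
\]
This Diophantine condition is invariant under $\Mod$ and, since $\varphi_th_\lambda=h_{\lambda e^{-2t}}\varphi_t$, under the horocycle flow. We reparameterize time by
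\begin{equation}\label{eq:time}
a=\sqrt{H^2-\Lambda}\,,\qquad t=\frac12\log\frac{H+a}2\,,
\end{equation}
so that $dH/dt=2a$ and $a=e^{2t}-\frac\Lambda4e^{-2t}$. We write $q_M(t)\in\cQ$ for the datum of $M\in\cS$ at time $t$. The following is the main result.

\begin{restatable}{thmx}{thmB}\label{thm:B}
For every $q\in\cD$ there is exactly one space-time $M=M_q\in\cS$ such that $q_M(t)$ is defined for all large $t$ and
\[
\dist\big(q_M(t),\varphi_tq\big)=O(e^{-Kt})\qquad\text{for every }K>0\,.
\]
The set $\cD$ has full measure in $\cQ$. The map $q\mapsto M_q$ is a $\Mod$-equivariant, measure-preserving bijection from $\cD$ onto a subset of full measure of $\cS$. For almost every $q$ the distance above is $O(\exp(-ce^t/t))$, with $c>0$.
\end{restatable}

Notice that $\cD$ depends neither on the angles nor on $\Lambda$. So, up to null sets, Theorem \ref{thm:B} canonically identifies the spaces $\cS$ for all masses and all cosmological constants.

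The differential $q$ plays the role of Mess' parameters. For $\gamma\in\pi_1(S\setminus\puct)$, let $i(q,\gamma)$ be the infimum of $\int|dx|$ over the free homotopy class of $\gamma$. This is the translation length of $\gamma$ on the real tree dual to the vertical foliation of $q$. For $q\in\cD$, let $\rho(q):\pi_1(S\setminus\puct)\to\SO_0(2,1)$ be the linear holonomy of the \emph{flat} space-time $M_q$.

\begin{restatable}{thmx}{thmC}\label{thm:C}
Let $q\in\cD$.
\begin{itemize}
\item For every $\Lambda$ and every $\gamma$, the length of the class $\gamma$ on the leaf of $M_q$ of mean curvature $H$ tends to $i(q,\gamma)$ as $H\to+\infty$.
\item If $\Lambda=0$, the translation part of the holonomy of $M_q$ is $\frac{d}{d\lambda}\big|_{\lambda=0}\rho(h_\lambda q)$.
\item If $\Lambda=-1$, the holonomy of $M_q$ is the pair $\big(\rho(h_1q),\rho(h_{-1}q)\big)$.
\end{itemize}
\end{restatable}

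Here $\R^{2,1}$ is identified with $\mathfrak{so}(2,1)$ by the cross product. The sign of this identification and the order of the two factors depend on orientation conventions.

Theorem \ref{thm:B} also transfers the ergodic theory of the Teichm\"uller flow to gravity. Let $m_1$ be the Masur--Veech probability measure on the moduli space of unit area differentials, and let $\hat q_M(t)$ be the image of $q_M(t)/\|q_M(t)\|$ in that space.

\begin{restatable}{corx}{corD}\label{cor:D}
For almost every $M\in\cS$ the curve $t\mapsto\hat q_M(t)$ equidistributes with respect to $m_1$. If $M$ is chosen according to any absolutely continuous probability measure on $\cS$, the law of $\hat q_M(t)$ converges to $m_1$ as $t\to+\infty$.
\end{restatable}

Thus, on its way to the big bang, the generic universe comes arbitrarily close to every conformal shape and every configuration of the particles. The frequencies with which it does so are independent of the masses.

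Reversing time, one attaches a differential to a big crunch as well. This gives the classical scattering map.

\begin{restatable}{corx}{corE}\label{cor:E}
If $\Lambda=-1$, almost every $M\in\cS$ has an asymptotic differential $q_-\in\cD$ at the big bang and one $q_+\in\cD$ at the big crunch. Up to null sets, $q_-\mapsto q_+$ is a $\Mod$-equivariant, measure-preserving involution of $\cQ$, and $\rho(h_{\pm1}q_+)=\rho(h_{\mp1}q_-)$.

If $\Lambda=0$ and $\chi>0$, almost every maximal surface likewise evolves to a big bang and a big crunch with asymptotic differentials in $\cD$, each of which determines the space-time.
\end{restatable}

\subsection*{Earlier work}
Without particles, the Hamiltonian reduction is due to Moncrief \cite{Mon} and global existence to Andersson, Moncrief and Tromba \cite{AMT}. The convergence of CMC surfaces to a real tree was conjectured in \cite{BG} and proved in \cite{And,Bel}. Their convergence to the Thurston boundary is studied in \cite{Mond,BMM}. Grafting rays, which describe the levels of the cosmological time, are compared with Teichm\"uller rays in \cite{Gup}.

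The solutions on the torus without particles follow Teichm\"uller geodesics exactly, and were proposed as a model of chaos in \cite{BeBr}. Other exact solutions governed by quadratic differentials, with cone angles multiple of $\pi$, appear in \cite[Chapter 7]{BB}. With particles, CMC data were related to $T^*\cT(S,\puct)$ by Krasnov and Schlenker \cite{KS}; see \cite{MeSe} for open universes. Chen and Tamburelli \cite{CT} constructed CMC foliations for angles less than $\pi$. Section \ref{sec:data} follows the lines of \cite{Mon,KS}. We give proofs because for angles larger than $\pi$ the principal curvatures are unbounded.

\subsection*{Outline of the paper}
In Section \ref{sec:data} we set up the Einstein flow on $\cQ$. In Section \ref{sec:global} we prove Theorem \ref{thm:A}. The key point is a bound on the average of the speed of the flow in each fiber of $\cQ$, uniform over Teichm\"uller space. In Section \ref{sec:teich} we write the flow in period coordinates and show that it is $C^1$-close to the Teichm\"uller flow when $\sqrt a\,\ell$ is large. Section \ref{sec:param} contains the proofs of Theorem \ref{thm:B} and of the corollaries. Theorem \ref{thm:C} is proved in Section \ref{sec:mess}, which ends with the questions we leave open.

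\section{Cauchy surfaces and quadratic differentials}\label{sec:data}

\subsection{The constraint equations}
A space-time with particles is an oriented and time-oriented three-manifold with a Lorentzian metric of curvature $\Lambda$ outside some lines. Near the $i$-th line it is modelled on $-d\tau^2+c(\tau)^2g_{\theta_i}$. Here $g_{\theta_i}$ is a disc of curvature $\Lambda$ with a cone point of angle $\theta_i$, and $c=\cos,1,\cosh$ for $\Lambda=-1,0,1$.

By a \emph{CMC surface} we mean a Cauchy surface such that:
\begin{itemize}
\item outside the particles it is smooth and space-like, and its shape operator $s$, for the future unit normal $\nu$, has constant trace $2H$;
\item near a particle it is a graph $\tau=f$, with $|df|\to0$ at the cone point;
\item its first fundamental form $I$ has cone singularities of angles $\theta_i$ in the sense of \cite{Tro}, and $s$ is square integrable.
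\end{itemize}
Let $X$ be the conformal structure of $I$, and put $S^*=S\setminus\puct$. Let $Q(X)\cong\C^d$ be the space of quadratic differentials with at worst simple poles at $\puct$, with the norm $\|q\|=\int|q|$. The Codazzi equation and the integrability of $s$ say that
\[
s=H\,\mathrm{Id}-b_q\,,\qquad b_q=I^{-1}\re q\,,\qquad q\in Q(X)\,;
\]
see \cite[Proposition 4.4]{BS}, whose proof does not use the curvature. The eigenvalues of $b_q$ are $\pm k$, where $k=|q|/I$. If $\cA$ is the area of $I$, the Gauss equation and the Gauss--Bonnet formula read
\begin{equation}\label{eq:gauss}
K_I=k^2-a^2\,,\qquad \int_Sk^2\da=a^2\cA+2\pi\chi\,.
\end{equation}

A smooth family in $\cQ$ can be represented, locally or along a path, by complex structures on $S$ which are constant near $\puct$. We call such families, and their first order variations, \emph{admissible}. We fix $\kappa>1$ so close to $1$ that $|z|^{2\beta_i}$ and $|z|^{-2-2\beta_i}$ are locally in $L^\kappa$.

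\begin{lemma}\label{lm:lich}
For $q\in\cQ$ and $a>0$ there is a unique conformal metric $I$ with cone angles $\theta_i$ satisfying \eqref{eq:gauss}. In an admissible family its conformal factor depends smoothly on the parameters and on $a^2$, in $W^{2,\kappa}(S)\cap C^\infty(S^*)$. The same holds for $q=0$ if $\chi<0$, and for $a=0$ if $\chi>0$.
\end{lemma}

\begin{proof}
Let $I_0$ be a conformal metric equal to $|z|^{2\beta_i}|dz|^2$ near $p_i$. For $I=e^{2u}I_0$ the equation is
\begin{equation}\label{eq:lich}
\Delta_0u=K_0+a^2e^{2u}-k_0^2e^{-2u}\,,\qquad k_0=|q|/I_0\,.
\end{equation}
The measures $\mathrm{dA}_0$ and $k_0^2\da_0$ have densities in $L^\kappa$. So the functional
\[
\int_S\big(|du|^2+2K_0u+a^2e^{2u}+k_0^2e^{-2u}\big)\da_0
\]
is finite and differentiable on $W^{1,2}$, by Trudinger's inequality. It is strictly convex, and in each case of the statement it is coercive, by the inequalities of Jensen and Poincar\'e. Its minimum solves \eqref{eq:lich} and lies in $W^{2,\kappa}\subset C^0$. The linearization of \eqref{eq:lich} is an isomorphism $W^{2,\kappa}\to L^\kappa$, so the implicit function theorem gives the smooth dependence.
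\end{proof}

We introduce the operator $\cL$ and the \emph{lapse} $N\in W^{2,\kappa}(S)$ by
\[
\cL=-\Delta_I+2(a^2+k^2)\,,\qquad \cL N=2\,.
\]
The maximum principle and Harnack's inequality give $0<N\leq a^{-2}$ on all of $S$. We will often use the following remark. If $f$ is bounded and smooth outside a finite set, and $(\cL f)\da$ has density in $L^\kappa$, then $f\in W^{2,\kappa}(S)$. Indeed, isolated singularities of bounded harmonic functions are removable. In particular the maximum principle applies to such an $f$.

\subsection{A neighborhood of a particle}
Let $\mathbb X$ be the model space $\mathrm{PSL}(2,\R)$, $\R^{2,1}$ or $\mathrm{dS}^3$, and let $G$ be the identity component of its isometry group. We identify $G$ with the bundle of oriented, time-oriented orthonormal frames. The data $(I,s)$ given by $(q,H)$ determine an equivariant immersion $\sigma:\widetilde{S^*}\to\mathbb X$, unique up to $G$.

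\begin{lemma}\label{lm:local}
The holonomy of $\sigma$ around $p_i$ is a rotation of angle $\theta_i$ about a time-like geodesic. Near $p_i$, $\sigma$ induces an embedding in the model of a particle, onto a graph $\tau=f$ with $|df|\to0$. In an admissible family, the variation of $\sigma$ has bounded tangential and normal components on any sector of finite angle at $p_i$.
\end{lemma}

\begin{proof}
Write $\beta=\beta_i$ and $z=e^{-\varrho+i\phi}$. By \eqref{eq:lich} the Euclidean Laplacian of $u$ is $O(|z|^{\epsilon-2})$ for some small $\epsilon>0$. Estimating the Newtonian potential gives $|du|=O(|z|^{\epsilon-1})$. The same bounds hold for derivatives with respect to the parameters.

Let $F=(e_1,e_2,\nu)$ be the adapted frame along $\sigma$, with $e_1$ radial. We measure the entries of $F^{-1}dF$ in the metric $d\varrho^2+d\phi^2$. They are the coframe of $I$, of size $O(|z|^{1+\beta})$, the forms $\II(e_j,\cdot)$, of size $O(|z|^{1+\beta}+|z|^{-\beta})$, and the connection form $(1+\beta)d\phi+*du$. Let $R$ generate the rotations about $\nu$, and put $\hat F=F\exp(-(1+\beta)\phi R)$. Then $\hat F^{-1}d\hat F=O(e^{-\epsilon\varrho})$, together with its derivatives with respect to the parameters.

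Hence $\hat F$ and its variation converge as $\varrho\to\infty$, uniformly for bounded $\phi$, and the limit $F_\infty$ does not depend on $\phi$. This proves the last claim, and shows that the holonomy is $F_\infty\exp(\theta_iR)F_\infty^{-1}$.

Use the coordinates $(\tau,w)\in\R\times\C$ of the model around the axis, centered at $F_\infty$. The convergence of $\hat F$ gives
\[
dw=e^{u(0)}z^\beta dz+o(|z|^\beta)\,,\qquad d\tau=o(|z|^\beta)\,.
\]
So the cone coordinate $w^{1/(1+\beta)}$ is a single-valued $C^1$ function of $z$, with invertible differential at $0$. The image is therefore a graph, and its slope tends to $0$.
\end{proof}

\subsection{The Einstein flow}
Under a normal displacement $f\nu$ one has $\dot I=2f\II$ and $\dot s=\Hess f-fs^2+\Lambda f\,\mathrm{Id}$. Denoting traceless parts by a subscript $0$, for $f=-N$ this gives
\begin{equation}\label{eq:normal}
\dot H=1\,,\qquad (\dot I)_0=2N\re q\,,\qquad (\re\dot q)_0=(\Hess N)_0\,.
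\end{equation}
The Beltrami differential of this variation is $\mu=N\bar q/I$.

\begin{prop}\label{pr:flow}
There is a smooth, $\Mod$-invariant, time-dependent vector field $V_H$ on $\cQ$, for $H\in\cH$, with the following properties.
\begin{enumerate}
\item Each integral curve consists of the data of a CMC foliation of a globally hyperbolic space-time with particles.
\item On $S^*$, $V_H$ differs from \eqref{eq:normal} by a Lie derivative. Its projection to $\cT(S,\puct)$ is the class of $\mu$.
\item $V_H$ is the Hamiltonian vector field of $\cA/2$, so its flow preserves $m$. Along an integral curve, $d\cA/dH=-2H\int N\da$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: definition of $V_H$.} Consider an admissible variation of $(q,H)$ which, to first order, changes the holonomy only by conjugation. After subtracting a Killing field, $\dot\sigma$ is equivariant. So $\dot\sigma=-f\nu+d\sigma(W)$ for a function $f$ and a vector field $W$ on $S^*$. By Lemma \ref{lm:local}, $f$ and $|W|_I$ are bounded. Since $\cL f=2\dot H$, we get $f=\dot HN$. Moreover, in the coordinate $z$,
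\begin{equation}\label{eq:shift}
W=O(|z|^{-\beta_i})=o(1)\qquad\text{at }p_i\,.
\end{equation}

If $\dot H=0$, the variation is the Lie derivative along $W$. Then $W$ is holomorphic near $\puct$ and vanishes at $\puct$, so the variation is zero in $\cQ$. The same argument shows that a Killing field invariant under the holonomy restricts to a holomorphic vector field on $X$ vanishing at $\puct$. Hence it is zero.

Consider the representations $\pi_1(S^*)\to G$ which send the peripheral loops to rotations of angles $\theta_i$. The conjugacy class of such a rotation has dimension $4$. The Lie algebra of $G$ has an invariant non-degenerate bilinear form, and we have just seen that the holonomy fixes none of its non-zero elements. So, as in \cite{Gol}, the relation of $\pi_1(S^*)$ is a submersion at the holonomy of $\sigma$. Near that point these representations form a manifold of dimension $12\mathsf g+4n-6=\dim\cQ+\dim G$.

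For fixed $H$, the holonomy map from $\cQ\times G$ to this manifold, defined locally, has injective differential. It is thus a local diffeomorphism. We let $V_H$ be the unique vector such that the variation $(\dot q,\dot H)=(V_H,1)$ preserves the holonomy up to conjugation.

\emph{Step 2: proof of (1) and (2).} Along an integral curve we can normalize the immersions $\sigma_H$ to have constant holonomy. Then $\partial_H\sigma=-N\nu+d\sigma(W)$. So $(x,H)\mapsto\sigma_H(x)$ is an equivariant local diffeomorphism, and we pull back the metric of $\mathbb X$.

Near $p_i$ the leaves are graphs $\tau=f_H$ in the model of a particle, by Lemma \ref{lm:local}. As $N$ is bounded below, $\partial_Hf_H$ is negative and bounded away from $0$. Hence these graphs are disjoint and fill an open subset of the model. We obtain a space-time with particles on which $-H$ is a time function and the leaves are its compact levels. They are Cauchy surfaces, which proves (1).

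The Beltrami differential of $V_H$ is $\mu+\bar\partial W$. By \eqref{eq:shift} and Stokes' formula, $\bar\partial W$ pairs to zero with $Q(X)$. This proves (2).

\emph{Step 3: proof of (3).} For an admissible variation $\delta$ write $\delta I=2vI+B$, where $B$ is traceless and compactly supported in $S^*$. Let $\eta$ be its Beltrami differential, and let $\delta q$ be the $(2,0)$-part of the variation of $q$. The Liouville form and its differential are
\[
\vartheta(\delta)=\re\int q\,\eta=\frac14\int\langle\re q,B\rangle\da\,,\qquad
d\vartheta(\delta_1,\delta_2)=\re\int(\delta_1q\,\eta_2-\delta_2q\,\eta_1)\,.
\]
The Lie derivative along $W$ does not contribute to $d\vartheta(V_H,\delta)$. To see this, split $W$ by a cut-off function. The part with compact support in $S^*$ gives the zero vector of $\cQ$. On the support of the other part $\eta=0$ and $\delta q$ is holomorphic with at worst simple poles, so \eqref{eq:shift} and Stokes' formula apply again. Thus by \eqref{eq:normal}
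\[
d\vartheta(V_H,\delta)=\frac14\int\langle\Hess N,B\rangle\da-\re\int\delta q\,\mu\,.
\]
On the other hand, the linearized Gauss equation is
\[
\cL v=\langle\re\delta q,\re q\rangle-\tfrac12\Div\Div B-2H\delta H\,.
\]
Since $\delta\cA=\int2v\da=\int N\cL v\da$, we find
\[
\delta\cA=-2\,d\vartheta(V_H,\delta)-2H\delta H\int N\da\,.
\]
This gives both claims in (3).
\end{proof}

The next lemma shows that $H=+\infty$ is really the beginning of the space-time, and that the foliation is not an additional structure.

\begin{lemma}\label{lm:intrinsic}
Let $M\in\cS$ be defined for all large $H$. In any globally hyperbolic extension of $M$ for which the leaves are Cauchy surfaces, the past of a leaf is contained in $M$. Two such elements of $\cS$ with a common marked extension are equal.
\end{lemma}

\begin{proof}
If the first claim fails, some point lies in the past of all the leaves. A regular point $x$ in its past is at Lorentzian distance at least $\epsilon>0$ from every leaf. Take a longest causal curve from $x$ to the leaf of mean curvature $H$.

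This curve meets no particle. At an interior first meeting point it would have a corner inside a wedge of angle at most $\theta_i/2<\pi$, and cutting the corner would make it longer. If it first met a particle at its endpoint it would not be orthogonal to the leaf, and moving the endpoint radially would make it longer. So it is a normal geodesic without interior focal points. By Raychaudhuri's inequality its length is $O(1/H)$, a contradiction.

Next let $\Sigma\subset M$ be a CMC surface of mean curvature $H'$. It touches the leaf of parameter $\max_\Sigma H$ from the future, so $H'\geq\max_\Sigma H$ by the maximum principle. This holds also when the contact point is on a particle. There the difference of the two Lipschitz graphs satisfies, in a bi-Lipschitz chart, a uniformly elliptic inequality in divergence form with bounded coefficients, and \cite[Theorem 8.18]{GT} applies. Similarly $H'\leq\min_\Sigma H$, so $\Sigma$ is a leaf.

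If $M$ and $M'$ have a common extension, the first claim shows that the leaves of $M'$ with large $H$ lie in $M$. They are then leaves of $M$, and the two integral curves coincide.
\end{proof}

\subsection{Period coordinates}\label{ss:periods}
The principal stratum $\cQ^0$ consists of the differentials with simple zeros and a pole at each $p_i$. It is open, connected and of full measure. For $q\in\cQ^0$, let $Z$ be the set of zeros and poles. Let $\hat X\to X$ be the double cover branched over $Z$, on which $\sqrt q$ is a one-form, and let $\iota$ be its involution. We also write $Z$ for its preimage in $\hat X$. (If $\mathsf g=n=1$ no differential has a pole. In that case we put $\cQ^0=\cQ$, $Z=\puct$, $\hat X=X$, and $\iota$ is the elliptic involution fixing $p_1$.)

The class of $\sqrt q$ in the $\iota$-odd part $H^1_-=H^1_-(\hat X,Z;\C)=H^1_-(\hat X;\C)$ gives local coordinates on $\cQ^0$. In these coordinates $\varphi_t$ is linear, and it is generated by the vector field $Y(q)=[\overline{\sqrt q}]$.

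If $\alpha$ is the variation of $\sqrt q$, then $\sqrt q\wedge\alpha=q\eta\,dz\wedge d\bar z$. So $\vartheta$ is a multiple of the imaginary part of the intersection pairing of $[\sqrt q]$ and $[\alpha]$. It follows that $m$ is a constant multiple of the Masur--Veech measure, which is Lebesgue measure in period coordinates. Put $\cQ_R=\{\|q\|\leq R\}/\Mod$, and set $\ell=0$ outside $\cQ^0$. We will use three classical facts.
\begin{itemize}
\item $m(\cQ_R)<\infty$ \cite{Mas,Vee}.
\item The flow $\varphi_t$ is mixing for $m_1$ \cite{Mas,Vee}.
\item $m(\cQ_R\cap\{\ell<\epsilon\})\leq C_R\,\epsilon^2$ \cite[\S10]{MS}.
\end{itemize}

\section{Global existence}\label{sec:global}

We begin with estimates which hold for every solution. Define
\[
E=\frac1{2a}\int_S(a^2+k^2)\da=a\cA+\frac{\pi\chi}a\,,\qquad\text{so that}\qquad\|q\|=\int_Sk\da\leq E\,.
\]

\begin{lemma}\label{lm:energy}
Along any solution, $|d\log\cA/dH|\leq2|H|/a^2$, and $E$ is non-increasing for $H\geq0$.
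\end{lemma}

\begin{proof}
The first claim follows from Proposition \ref{pr:flow} and $N\leq a^{-2}$. The Cauchy--Schwarz inequality for the positive form $\int f\cL f'\da$, applied to $N$ and $1$, gives $(2\cA)^2\leq\big(2\int N\da\big)\cdot4aE$. As $da/dH=H/a$,
\[
\frac{dE}{dH}=\frac H{a^2}\Big(a\cA-\frac{\pi\chi}a-2a^3\!\int N\da\Big)
\leq\frac H{a^2}\Big(a\cA-\frac{\pi\chi}a-\frac{a^2\cA^2}E\Big)=-\frac{\pi^2\chi^2H}{a^4E}\,.\qedhere
\]
\end{proof}

\begin{lemma}\label{lm:continue}
Suppose that a solution is defined on an interval with compact closure in $\cH$, and that its projection to $\cT(S,\puct)$ has finite Teichm\"uller length. Then it extends beyond the endpoints.
\end{lemma}

\begin{proof}
The Teichm\"uller metric is complete, and $\|q\|$ is bounded by Lemma \ref{lm:energy}. So the solution stays in a compact subset of $T^*\cT(S,\puct)$, and we only have to keep it away from the zero section.

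If $\chi<0$, the Hamiltonian $\cA$ is smooth on all of $T^*\cT(S,\puct)$. By \eqref{eq:gauss} it is minimal on the zero section. That section thus consists of stationary points, and cannot be approached in finite time.

If $\chi\geq0$, choose $I_0$ with $K_0\geq0$. Define $\epsilon>0$ by requiring $a^2\epsilon^2$ to be the mean of $k_0^2$ for $\mathrm{dA}_0$, and solve
\[
\Delta_0v=a^2\epsilon-k_0^2/\epsilon\,,\qquad\min v=0\,.
\]
Over a compact subset of Teichm\"uller space, $\epsilon$ is comparable to $\|q\|$ and $\sup v=O(\|q\|)$. The function $v+\frac12\log\epsilon$ is a supersolution of \eqref{eq:lich}, so $\cA=O(\|q\|)$. But $\cA$ is bounded below by Lemma \ref{lm:energy}.
\end{proof}

Let $\mathsf v_H(q)=\sup\{|\int\phi\,\mu|:\phi\in Q(X),\ \|\phi\|=1\}$ be the Teichm\"uller speed of the flow. The following is the main estimate of this section.

\begin{prop}\label{pr:speed}
For every $X\in\cT(S,\puct)$, the mean of $\mathsf v_H$ over the ball $\{\|q\|\leq R\}$ of $Q(X)$ is at most $C(1+aR)/(a^2R)$, where $C$ depends only on $\mathsf g$ and $n$.
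\end{prop}

\begin{proof}
We first apply Ahlfors' proof of the Schwarz lemma to $I^*=k^2I=k|q|$. Let $g_X$ be the complete hyperbolic metric of $X\setminus\puct$, and let $\pi_x$ be a universal covering by the unit disc with $\pi_x(0)=x$. Write $\pi_x^*q=f\,dz^2$, and identify conformal metrics on the disc with their densities. Where $f\neq0$, the Gauss equation gives
\[
\Delta\log I^*=2\big(I^*-a^2|f|^2/I^*\big)\,.
\]
The density $g'=16(1-4|z|^2)^{-2}$ on $\{|z|<1/2\}$ satisfies $\Delta\log g'=2g'$. The ratio $I^*/g'$ has an interior maximum, at which $f\neq0$. There $I^*-a^2|f|^2/I^*\leq g'$, whence $I^*\leq g'+a|f|$. Using the mean value inequality for $f$, we get
\begin{equation}\label{eq:schwarz}
\frac{I^*}{g_X}(x)\leq4+Ca\int_{|z|<3/4}|\pi_x^*q|\,.
\end{equation}

Choose an Auerbach basis $\phi_1,\dots,\phi_d$ of $Q(X)$. This means that $\|\phi_j\|=1$ and that the coordinates of any $\phi$ have modulus at most $\|\phi\|$. Put $\Phi=\max_j|\phi_j|$, so that $|\phi|\leq d\,\|\phi\|\Phi$. By \eqref{eq:schwarz}, for all $q$ with $\|q\|\leq R$ we have
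\[
I^*\leq P:=\Big(4+CaR\sum_j\int_{|z|<3/4}|\pi_x^*\phi_j|\Big)g_X\,.
\]
The number of lifts of $y$ within a given distance of a lift of $x$ is symmetric in $x$ and $y$. So Fubini's theorem and the Gauss--Bonnet formula give $\int_XP\leq C(1+aR)$. Since $|\mu|=Nk\leq a^{-2}I^*/|q|$,
\[
\mathsf v_H(q)\leq\frac d{a^2}\int_X\frac\Phi{|q|}\,P\,.
\]

Neither $P$ nor $\Phi$ depends on $q$. It thus suffices to show that, at each point, the mean of $\Phi/|q|$ over the ball is at most $C/R$. In the coordinates of the basis, the ball lies between the polydiscs of radii $R/d$ and $R$. So we may take the mean over the larger polydisc, at the cost of a factor $d^{2d}$. Integrate first in a coordinate $c_j$ for which $|\phi_j|=\Phi$ at the given point. The claim follows because the mean of $|c_j-c|^{-1}$ over $\{|c_j|\leq R\}$ is at most $2/R$ for every $c\in\C$.
\end{proof}

We conclude by an argument familiar from the study of collisions in mechanics; compare \cite{Aiz}.

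\thmA*

\begin{proof}
Fix a compact interval $\cH'\subset\cH$, a point $H_0\in\cH'$ and $A>0$. Let $U\subset\cQ/\Mod$ be the set of data at time $H_0$ with $\cA\leq A$. By Lemma \ref{lm:energy}, the solutions starting in $U$ stay in some $\cQ_R$ as long as they exist and $H\in\cH'$.

Let $\mathrm{len}(q)$ be the Teichm\"uller length of this part of the solution starting at $q$. The flow is injective and preserves $m$, and $m$ induces Lebesgue measure on the fibers of $\cQ$. So Proposition \ref{pr:speed} gives
\[
\int_U\mathrm{len}\;dm\leq\int_{\cH'}\int_{\cQ_R}\mathsf v_H\,dm\,dH\leq C(\cH',R)\,m(\cQ_R)<\infty\,.
\]
By Lemma \ref{lm:continue}, almost every solution starting in $U$ is defined on all of $\cH'$. Countably many choices of $\cH'$, $H_0$ and $A$ prove the theorem.
\end{proof}

\section{Relations with the Teichm\"uller flow}\label{sec:teich}

For $q\in\cQ^0$ and $v\in H^1_-$, set
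\[
\|v\|_q=\sup_\gamma\frac{|v(\gamma)|}{|\gamma|}\,,
\]
where $\gamma$ ranges over the saddle connections of $\hat X$ and $|\gamma|$ is the flat length. This is a continuous Finsler metric, and $\dist$ is the associated distance. By \cite[\S2.2.2]{AGY}, $\dist$ is complete, $\log\ell$ is $1$-Lipschitz, $\|Y\|=1$, and $\varphi_t$ is $e^{2|t|}$-Lipschitz. (Completeness is stated there for area one. The proof is the same here, as $\log\|q\|$ is Lipschitz by Lemma \ref{lm:form} below.)

In the time $t$ of \eqref{eq:time}, the Einstein flow is generated by $Y_t=2aV_H$. We denote by $D$ the derivative in period coordinates.

\begin{prop}\label{pr:close}
There are constants $L_0$ and $C$ such that, if $q\in\cQ^0$ and $L:=\sqrt a\,\ell(q)\geq L_0$, then
\[
\|Y_t-Y\|_q+\|D(Y_t-Y)\|_q\leq Ce^{-L/8}\,.
\]
\end{prop}

Throughout this section, lengths and derivatives refer to the flat metric $a|q|$, and $\zeta$ is a flat coordinate with $d\zeta^2=aq$. Let $r$ be the distance from $Z$. The shortest saddle connection has length $L$, so $\{r<L/2\}$ is a disjoint union of standard cones. Define functions $w$ and $\psi$ on $X\setminus Z$ by
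\[
aI=e^w|q|\,,\qquad2a^2N=1+\psi\,.
\]
Then $k=ae^{-w}$ and $|\psi|\leq1$. The Gauss equation and the lapse equation become
\begin{equation}\label{eq:sinh}
\Delta w=4\sinh w\,,\qquad(-\Delta+4\cosh w)\psi=4\sinh w\,.
\end{equation}

We need two lemmas before the proof of Proposition \ref{pr:close}. For $w$, the first one is the estimate of Wolf \cite{Wol} and Minsky \cite{Min} for harmonic maps.

\begin{lemma}\label{lm:decay}
On $\{r\geq2\}$, the functions $w$, $\psi$ and their derivatives of order $j$ are bounded by $C_je^{-r}$. On $\{r\geq\epsilon\}$, $|w|$ is bounded by a constant depending only on $\epsilon$.
\end{lemma}

\begin{proof}
A point at distance $r$ from $Z$ is the center of an immersed Euclidean disc of radius $r$. The second claim is therefore the Keller--Osserman bound \cite{Oss}, applied to $\pm w$.

For the first claim, work on the disc of radius $r-1$, where $|w|\leq C$. The function $b=\cosh(\sqrt2x)+\cosh(\sqrt2y)$ satisfies $\Delta b=2b$ and $b\geq\cosh\sqrt{x^2+y^2}$. Since $\Delta|w|\geq4|w|$, the maximum principle gives $|w|\leq Ce^{-r}b$. Then $\Delta|\psi|\geq4|\psi|-Ce^{-r}b$, which gives $|\psi|\leq C'e^{-r}b$. Interior elliptic estimates bound the derivatives.
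\end{proof}

\begin{lemma}\label{lm:form}
If $L\geq L_0$ and $\|v\|_q\leq1$, the class $\sqrt a\,v$ is represented by a smooth, closed, $\iota$-odd form $\alpha$ on $\hat X$ which vanishes on $\{r\leq L/8\}$ and satisfies $|\nabla^j\alpha|\leq C_j$ for all $j\geq0$.
\end{lemma}

\begin{proof}
Let $\tilde Z$ be the preimage of $Z$ in the universal cover of $\hat X$. Integrating $\sqrt a\,v$ gives a function $f:\tilde Z\to\C$, which deck transformations change by additive constants. Shortest paths between points of $\tilde Z$ are unions of saddle connections, so $f$ is $1$-Lipschitz.

Extend the real and imaginary parts of $f$ by McShane's formula, that is, by $x\mapsto\inf_{z\in\tilde Z}(\re f(z)+d(x,z))$ and its analogue. Precompose with the $2$-Lipschitz radial map which collapses each component of $\{r\leq L/4\}$ to its center and is the identity on $\{r\geq L/2\}$. Then convolve, in flat charts, with a radial mollifier of radius $1$.

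These operations preserve both the equivariance and the values on $\tilde Z$. The odd part of the differential of the resulting function is the required form.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:close}]
A Lie derivative changes $\sqrt q$ by an exact form. So by Proposition \ref{pr:flow} we can compute the periods of $V_H$, on loops of $\hat X\setminus Z$, from \eqref{eq:normal}. In a coordinate with $q=dz^2$, that variation of $dz$ is the closed odd form
\[
(\nabla_z\nabla_zN)\,dz+Nk\,d\bar z\,,
\]
where $\nabla$ is the Levi-Civita connection of $I$. Multiplying by $2a$ and rescaling, we find that $\sqrt a\,(Y_t-Y)$ is the class of
\begin{equation}\label{eq:error}
\varepsilon=(\psi_{\zeta\zeta}-w_\zeta\psi_\zeta)\,d\zeta+\big((1+\psi)e^{-w}-1\big)\,d\bar\zeta\,.
\end{equation}
By Lemma \ref{lm:decay}, $|\varepsilon|\leq Ce^{-L/4}$ on $\{r\geq L/4\}$.

Now let $\|v\|_q\leq1$, and deform $d\zeta$ in the direction of the form $\alpha$ of Lemma \ref{lm:form}, keeping $a$ fixed. We denote derivatives along this deformation by a dot. The flat structure does not change near $Z$. So the deformation is admissible, and $\dot w$ and $\dot\psi$ are bounded by Lemma \ref{lm:lich}. Differentiating \eqref{eq:sinh} gives
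\begin{align*}
(-\Delta+4\cosh w)\dot w&=\dot\Delta w\,,\\
(-\Delta+4\cosh w)\dot\psi&=\dot\Delta\psi+4(\cosh w-\psi\sinh w)\dot w\,.
\end{align*}
The operator $\dot\Delta$ is supported in $\{r\geq L/8\}$, and its coefficients have bounded derivatives. Hence $\dot\Delta w$, $\dot\Delta\psi$ and their derivatives are $O(e^{-L/8})$.

The operator on the left is a positive multiple of $\cL$, so the maximum principle holds across $Z$. Comparison with constants gives $|\dot w|\leq Ce^{-L/8}$ on all of $X$. The right-hand side of the second equation is then at most $Ce^{-L/8}\cosh w$ in modulus, and so $|\dot\psi|\leq Ce^{-L/8}$ too. By interior estimates and \eqref{eq:error}, $|\dot\varepsilon|\leq Ce^{-L/8}$ on $\{r\geq L/4\}$.

Finally, let $\gamma$ be a saddle connection of $\hat X$. The value of an odd class on $\gamma$ is half of its period on the loop $\gamma-\iota\gamma$. Replace each arc of this loop inside $\{r<L/4\}$ by an arc of the circle $\{r=L/4\}$. Each replacement adds length at most $CL$, and corresponds to a crossing of $\{r<L/2\}$ of length at least $L/2$. We get a homologous loop in $\{r\geq L/4\}$, of length at most $C|\gamma|$. Integrating $\varepsilon$ and $\dot\varepsilon$ on it proves the proposition.
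\end{proof}

\section{A parameterization of generic space-times with particles}\label{sec:param}

\subsection{Prescribing the big bang}
We say that a function of $t$ is \emph{negligible} if it is $O(e^{-Kt})$ for every $K$. To factor out the Teichm\"uller flow we put $\xi(t)=\varphi_{-t}q_M(t)$. On $\cQ^0$ the Einstein equation becomes
\begin{equation}\label{eq:inter}
\frac{d\xi}{dt}=G_t(\xi)\,,\qquad G_t(\xi)=D\varphi_{-t}\,(Y_t-Y)(\varphi_t\xi)\,.
\end{equation}
By Proposition \ref{pr:close}, if $t\geq0$ and $\sqrt a\,\ell(\varphi_t\xi)\geq L_0$ then
\begin{equation}\label{eq:G}
\|G_t\|_\xi+\|DG_t\|_\xi\leq Ce^{4t}\exp\big(-\sqrt a\,\ell(\varphi_t\xi)/8\big)\,.
\end{equation}
Recall that $\sqrt a/e^t\to1$.

\begin{lemma}\label{lm:wave}
Let $q\in\cD$, and work in a period chart at $q$ with the norm $|\cdot|=\|\cdot\|_q$. For every large $T$ the following hold.
\begin{enumerate}
\item Let $T'\in[T,\infty]$ and $|\xi'-q|\leq\frac12e^{-3T'}$. Then \eqref{eq:inter} has a unique solution on $[T,T']$ with $\xi(T')=\xi'$ and $|\xi(t)-q|\leq e^{-3t}$. For $T'=\infty$, $|\xi(t)-q|$ is negligible. We put $\Psi_{T'}(\xi')=\xi(T)$.
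\item As $T'\to\infty$, $\Psi_{T'}(\xi')$ tends to $\Psi_\infty(q)$ and $D\Psi_{T'}(\xi')$ tends to a linear map $A_q$, uniformly in $\xi'$.
\item The curve $\Psi_\infty(h_\lambda q)$ is differentiable at $\lambda=0$, with derivative $A_q\big(\frac{d}{d\lambda}\big|_{0}h_\lambda q\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B_t=\{|\xi-q|\leq e^{-3t}\}$. For large $t$ and $\xi\in B_t$ we have $\dist(\varphi_t\xi,\varphi_tq)\leq2e^{-t}$, so $\ell(\varphi_t\xi)\geq\ell(\varphi_tq)/2$. By \eqref{eq:G} and the definition of $\cD$, $\sup_{B_t}(|G_t|+|DG_t|)$ is negligible. Take $T$ so that it is at most $e^{-5t}$ for $t\geq T$. Then
\[
\xi(\cdot)\longmapsto\xi'-\int_{\cdot}^{T'}G_\tau(\xi(\tau))\,d\tau
\]
preserves the set of continuous paths with $\xi(t)\in B_t$, and contracts the supremum norm by a factor $1/2$. This proves (1).

The same contraction shows that the solutions for $T'$ and for $\infty$ differ by at most $3e^{-3T'}$ on $[T,T']$. The differential $D\Psi_{T'}$ is obtained from the linearized equation. Its coefficients $DG_t(\xi(t))$ converge locally uniformly as $T'\to\infty$, and are dominated by $e^{-5t}$. This proves (2).

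For small $\lambda$ and $t\geq0$ we have $\ell(\varphi_th_\lambda q)\geq\ell(\varphi_tq)/2$. So everything above holds for $h_\lambda q$, uniformly in $\lambda$. The curves $\lambda\mapsto\Psi_{T'}(h_\lambda q)$ therefore converge in $C^1$, which gives (3).
\end{proof}

\subsection{Almost every big bang is obtained}
Let $\cS_\cD$ be the set of those $M\in\cS$ for which $q_M(t)$ is defined for all large $t$ and $e^t\ell(q_M(t))/t\to\infty$.

\begin{lemma}\label{lm:BC}
For almost every $M\in\cS$ we have $\ell(q_M(t))\geq e^{-2}/t$ for all large $t$. The same holds for $\ell(\varphi_tq)$, for almost every $q\in\cQ$. In particular $\cS_\cD$ and $\cD$ have full measure.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:A} it suffices to consider, for each $R$, the global solutions with $E\leq R$ at $t=1$. We work modulo $\Mod$. By Lemma \ref{lm:energy} these solutions stay in $\cQ_R$ for all $t\geq1$.

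The flow preserves $m$. So for an integer $j\geq1$, the solutions with $\ell(q_M(j))<1/j$ have measure at most $C_R/j^2$. By the Borel--Cantelli lemma, almost every solution has $\ell(q_M(j))\geq1/j$ for all large $j$.

Let $j$ be large and $t\in[j,j+1]$. As long as $\ell\geq e^{-3}/j$, Proposition \ref{pr:close} gives $\|Y_t\|\leq2$. Since $\dist$ is complete and $\log\ell$ is $1$-Lipschitz, the solution stays in $\cQ^0$ on $[j,j+1]$, with $\ell\geq e^{-2}/j$. The proof for $\varphi_t$ is the same.
\end{proof}

\thmB*

\begin{proof}
The maps $\varphi_{\pm t}$ are $e^{2t}$-Lipschitz. So $\dist(q_M(t),\varphi_tq)$ is negligible if and only if $\dist(\xi(t),q)$ is. Lemma \ref{lm:wave}(1) then gives the existence and uniqueness of $M_q$. As $q=\lim\xi(t)$, the map $q\mapsto M_q$ is injective. It is equivariant by uniqueness, and it takes values in $\cS_\cD$ because $\log\ell$ is Lipschitz.

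Conversely, let $M\in\cS_\cD$. By \eqref{eq:G} the speed of $\xi$ is negligible. By completeness $\xi(t)$ converges to some $\Omega(M)\in\cQ^0$, with negligible error. Hence $\dist(q_M(t),\varphi_t\Omega(M))$ is negligible, so $\Omega(M)\in\cD$ and $M=M_{\Omega(M)}$. Thus $\Omega:\cS_\cD\to\cD$ is a bijection. Both sets have full measure by Lemma \ref{lm:BC}. Inserting the bound of that lemma in \eqref{eq:G} and integrating gives the rate $O(\exp(-ce^t/t))$.

It remains to compare the measures. For an integer $j\geq1$ put $\Omega_j(M)=\varphi_{-j}q_M(j)$. This is a measure-preserving bijection from an open subset of $\cS$ onto $\cQ$. We have $\Omega_j\to\Omega$ on $\cS_\cD$. By Lemma \ref{lm:wave}(2) with $\xi'=q$, we also have $\Omega_j^{-1}\to\Omega^{-1}$ on $\cD$. In particular $\Omega$ and $\Omega^{-1}$ are Borel maps. For open sets $U\subset\cQ$ and $U'\subset\cS$, Fatou's lemma gives
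\[
m(\Omega^{-1}U)\leq\liminf_jm(\Omega_j^{-1}U)=m(U)\,,\qquad m(\Omega U')\leq\liminf_jm(\Omega_jU')\leq m(U')\,.
\]
By outer regularity these inequalities hold for all Borel sets. Together they show that $\Omega$ preserves $m$.
\end{proof}

\subsection{Chaos and scattering}

\corD*

\begin{proof}
Since $m_1$ is a probability measure carried by the principal stratum, it suffices to test on a continuous function $f$ with compact support in that stratum. Such a function is uniformly continuous for $\dist$. Let $\hat q$ be the image of $\Omega(M)/\|\Omega(M)\|$ in moduli space. By Theorem \ref{thm:B}, $f(\hat q_M(t))-f(\varphi_t\hat q)\to0$ for almost every $M$.

The map $M\mapsto\hat q$ pulls back null sets to null sets. So the first claim follows from Birkhoff's theorem for $\varphi_t$. The second follows from mixing and dominated convergence.
\end{proof}

\corE*

\begin{proof}
Reversing time changes $(q,H)$ into $(-q,-H)$. For $\Lambda=-1$ this defines a measure-preserving equivariant involution $\Theta$ of $\cS$. We put $q_-=\Omega(M)$ and $q_+=\Omega(\Theta M)$. The scattering map is then $\Omega\Theta\Omega^{-1}$. By formula \eqref{eq:ads} below, $\Theta$ exchanges the two components of the holonomy. So the identity between representations follows from Theorem \ref{thm:C}.

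Let $\Lambda=0$ and $\chi>0$. By the last sentence of Lemma \ref{lm:lich}, Proposition \ref{pr:flow} holds for all $H\in\R$, with the same proof. Every datum at $H=0$ evolves up to $H=\pm1/j$ for some integer $j$, and the flow preserves $m$. So the data at $H=0$ which lead to the exceptional set of Theorem \ref{thm:B}, in either direction, form a null set.
\end{proof}

\section{The initial singularity and the holonomy}\label{sec:mess}

\thmC*

\subsection{The real tree}
We prove the first claim. Represent $H^1_-$ by a finite-dimensional space of closed odd forms vanishing near $Z$. Then $\xi(t)$ is given by $\sqrt q+\alpha_t$, where $\alpha_t$ is negligible. This identifies all the leaves with the flat surface of $q$, in such a way that $Z$ is fixed and, uniformly,
\begin{equation}\label{eq:kasner}
a|q_M(t)|=(1+o(1))(e^{4t}dx^2+dy^2)\,,\qquad I=(1+o(1))\,e^w(dx^2+e^{-4t}dy^2)\,.
\end{equation}
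We use $r$, $L$ and $w$ as in Section \ref{sec:teich}. Notice that $L\to\infty$.

For the upper bound, fix a smooth loop in $S\setminus Z$ representing $\gamma$. By \eqref{eq:kasner}, $r$ is bounded below on it. So $w$ is uniformly bounded there, by Lemma \ref{lm:decay}. At a point which is not on a vertical leaf issuing from $Z$ we have $r\to\infty$, hence $w\to0$. The remaining points of the loop have measure zero for $|dx|$. By dominated convergence the $I$-length of the loop tends to $\int|dx|$. Taking the infimum over loops, the upper limit of the length of $\gamma$ is at most $i(q,\gamma)$.

For the lower bound we may assume that $\gamma$ is neither trivial nor a power of a peripheral loop, since otherwise $i(q,\gamma)=0$. Then no loop representing $\gamma$ is contained in $\{r<L/2\}$. Take any such loop, and consider one of its excursions in $\{r<L/2\}$ which reaches $\{r\leq\sqrt L\}$. Replace the part between the first and the last point on $\{r=\sqrt L\}$ by an arc, homotopic to it in $S^*$, of flat length at most $3\sqrt L$. This can be done by moving radially and winding very close to the center.

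Each of these excursions keeps flat length at least $L-2\sqrt L$. On the unchanged part of the loop $|w|\leq Ce^{-\sqrt L}$. So the length of the new loop for the metric $|q_M(t)|/a$ is at most $1+o(1)$ times the $I$-length of the original loop, uniformly in the loop. By \eqref{eq:kasner} it is also at least $(1-o(1))\,i(q,\gamma)$. This proves the first claim.\qed

\subsection{The holonomy}
For $Q\in\cQ$, let $\hol_0(Q)$ be the linear holonomy of the flat datum $(Q,1)$. By scaling, the flat datum $(q',H)$ has linear holonomy $\hol_0(Hq')$. The following lemma is a form of well-known relations between CMC surfaces and their associated families; compare \cite{KS} and \cite[Theorem B]{BS}.

\begin{lemma}\label{lm:assoc}
For $\Lambda=-1$, the holonomy of the datum $(q',H)$ is
\begin{equation}\label{eq:ads}
\big(\hol_0((H+i)q'),\ \hol_0((H-i)q')\big)\,.
\end{equation}
For $\Lambda=0$, its translation part is $\frac d{d\epsilon}\big|_{\epsilon=0}\hol_0(e^{i\epsilon/H}Hq')$.
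\end{lemma}

\begin{proof}
Let $\bar\nabla$ be the connection induced by $\mathbb X$ on $TS^*\oplus\R\nu$. Let $J$ be the complex structure of $X$, and choose the sign of the cross product so that $v\boxtimes\nu=Jv$. The connection $\bar\nabla^\epsilon_v=\bar\nabla_v+\epsilon\,v\boxtimes\cdot$ is metric, its tangential part is the Levi-Civita connection of $I$, and $\bar\nabla^\epsilon\nu=s+\epsilon J$.

Write $H+i\epsilon=|H+i\epsilon|e^{i\omega}$. The parallel rotation $e^{-\omega J}$ of $TS^*$ conjugates $\bar\nabla^\epsilon$ to the connection of the same form with operator
\[
e^{-\omega J}(s+\epsilon J)=|H+i\epsilon|\,\mathrm{Id}-b_{e^{i\omega}q'}\,.
\]

If $\Lambda=-1$, then $\bar\nabla^{\pm1}$ are induced by the left and right invariant flat connections of $\mathrm{PSL}(2,\R)$. Their holonomies are the two components of the holonomy of $\sigma$. Since $|H\pm i|=a$, the metric $I$ and the operator above are the embedding data of the flat datum $(e^{i\omega}q',a)$. This gives \eqref{eq:ads}.

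If $\Lambda=0$, then to first order in $\epsilon$ we obtain the flat datum $(e^{i\epsilon/H}q',H)$. The derivative of the holonomy of $\bar\nabla^\epsilon$ is, up to sign, the class of the closed form $d\sigma$. This class is the translation part of the holonomy of $\sigma$.
\end{proof}

We can now prove the last two claims of Theorem \ref{thm:C}. Multiplying a differential by $e^{i\omega}$ rotates its flat coordinates by $\omega/2$. If $R_{\omega/2}$ is this rotation,
\begin{equation}\label{eq:matrix}
\varphi_{-t'}R_{\omega/2}\,\varphi_t=
\begin{pmatrix}e^{t-t'}\cos\frac\omega2&-e^{-t-t'}\sin\frac\omega2\\[2pt] e^{t+t'}\sin\frac\omega2&e^{t'-t}\cos\frac\omega2\end{pmatrix}.
\end{equation}
We apply Lemma \ref{lm:wave} to the flat Einstein flow, for which $H=e^{2t}$. Let $\mathcal R(\xi)=\hol_0(e^{2T}\varphi_T\xi)$, regarded locally as a smooth map to the space of representations. The holonomy is constant along a solution. So the flat solution with $\xi(T')=\xi'$ has linear holonomy $\mathcal R(\Psi_{T'}(\xi'))$, and $\rho=\mathcal R\circ\Psi_\infty$.

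\emph{The flat case.} Let $\xi(t)$ be the solution corresponding to $M_q$. Apply Lemma \ref{lm:assoc} at time $t$, and use \eqref{eq:matrix} with $t'=t$ and $\omega=\epsilon e^{-2t}$. For every large $t$, the translation part of the holonomy is the class of
\[
D\mathcal R\circ D\Psi_t(\xi(t))\left[\begin{pmatrix}0&-e^{-4t}/2\\1/2&0\end{pmatrix}\xi(t)\right].
\]
As $t\to\infty$ the vector in brackets tends to $\frac{d}{d\lambda}\big|_0h_\lambda q$. By Lemma \ref{lm:wave}(2) and (3), the whole expression tends to $\frac{d}{d\lambda}\big|_0\rho(h_\lambda q)$.

\emph{The Anti-de Sitter case.} Let $\xi(t)$ now correspond to the Anti-de Sitter space-time $M_q$, and let $(\rho_+,\rho_-)$ be its holonomy. Define $t'$ by $e^{2t'}=a$, and put $\omega=\arg(H\pm i)$. By Lemma \ref{lm:assoc}, $\rho_\pm$ is the linear holonomy of the flat solution whose value at time $t'$ is $\xi'=\varphi_{-t'}R_{\omega/2}\,\varphi_t\,\xi(t)$.

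We have $t'-t=O(e^{-4t})$ and $\sin\omega=\pm1/a$. So \eqref{eq:matrix} gives $\xi'=h_{\pm1}q+O(e^{-4t})$. Lemma \ref{lm:wave}(2), applied at $h_{\pm1}q\in\cD$, shows that $\rho(h_{\pm1}q)$ lies in the closure of the conjugacy class of $\rho_\pm$.

By Step 1 of Proposition \ref{pr:flow}, $\rho(h_{\pm1}q)$ fixes no non-zero vector of $\R^{2,1}\cong\mathfrak{so}(2,1)$. Its conjugacy class thus has the maximal dimension $3$. Conjugacy classes are semi-algebraic, so a class in the boundary of another has smaller dimension. Hence $\rho(h_{\pm1}q)$ is conjugate to $\rho_\pm$. This completes the proof of Theorem \ref{thm:C}.\qed

\begin{remark}
Suppose there are no particles. The first claim of Theorem \ref{thm:C} and \cite{Bel} identify the vertical foliation of $q$ with Mess' lamination of the flat space-time $M_q$. The second claim then says that $\lambda\mapsto\rho(h_\lambda q)$ is an earthquake path along that lamination. So the map $q\mapsto M_q$ conjugates the horocycle flow to the earthquake flow almost everywhere. The existence of such a conjugacy is a theorem of Mirzakhani \cite{Mir}, of which we obtain a Lorentzian proof.
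\end{remark}

\subsection{What remains open}
Our results concern the space-times which contain a CMC surface. By Step 1 of Proposition \ref{pr:flow} their holonomies fill an open subset of the space of representations with the given peripheral rotations, but we have not addressed the existence of a CMC surface in an arbitrary space-time with particles. We have not described the null set $\cS\setminus\cS_\cD$. Finally, for $\Lambda=0$ and $\chi>0$ we have not shown that almost every expanding universe reaches a maximal surface. This is what would be needed for the flat scattering map of Corollary \ref{cor:E} to be defined almost everywhere on $\cQ$.

\begin{thebibliography}{BMM}

\bibitem[Aiz]{Aiz} M. Aizenman, \emph{A sufficient condition for the avoidance of sets by measure preserving flows in $\R^n$}, Duke Math. J. 45 (1978).

\bibitem[And]{And} L. Andersson, \emph{Constant mean curvature foliations of simplicial flat spacetimes}, Comm. Anal. Geom. 13 (2005).

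\bibitem[AMT]{AMT} L. Andersson, V. Moncrief and A. Tromba, \emph{On the global evolution problem in $2+1$ gravity}, J. Geom. Phys. 23 (1997).

\bibitem[AGY]{AGY} A. Avila, S. Gou\"ezel and J.-C. Yoccoz, \emph{Exponential mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES 104 (2006).

\bibitem[Bel]{Bel} M. Belraouti, \emph{Sur la g\'eom\'etrie de la singularit\'e initiale des espaces-temps plats globalement hyperboliques}, Ann. Inst. Fourier 64 (2014); \emph{Asymptotic behavior of Cauchy hypersurfaces in constant curvature space-times}, Geom. Dedicata 190 (2017).

\bibitem[BMM]{BMM} M. Belraouti, A. Mesbah and L. Messaci, \emph{Asymptotic behavior of Moncrief lines in constant curvature space-times}, preprint.

\bibitem[BB]{BB} R. Benedetti and F. Bonsante, \emph{Canonical Wick rotations in 3-dimensional gravity}, Mem. Amer. Math. Soc. 198 (2009).

\bibitem[BG]{BG} R. Benedetti and E. Guadagnini, \emph{Cosmological time in $(2+1)$-gravity}, Nuclear Phys. B 613 (2001).

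\bibitem[BeBr]{BeBr} I. Bengtsson and J. Br\"annlund, \emph{$2+1$ gravity, chaos and time machines}, arXiv:gr-qc/0012018.

\bibitem[BoSc]{BoSc} F. Bonsante and J.-M. Schlenker, \emph{AdS manifolds with particles and earthquakes on singular surfaces}, Geom. Funct. Anal. 19 (2009).

\bibitem[BS]{BS} F. Bonsante and A. Seppi, \emph{On Codazzi tensors on a hyperbolic surface and flat Lorentzian geometry}, arXiv:1501.04922.

\bibitem[CT]{CT} Q. Chen and A. Tamburelli, \emph{Constant mean curvature foliation of globally hyperbolic $(2+1)$-spacetimes with particles}, arXiv:1705.03674.

\bibitem[GT]{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[Gol]{Gol} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).

\bibitem[Gup]{Gup} S. Gupta, \emph{Asymptoticity of grafting and Teichm\"uller rays}, Geom. Topol. 18 (2014).

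\bibitem[tH1]{tH1} G. 't Hooft, \emph{The evolution of gravitating point particles in $2+1$ dimensions}, Class. Quantum Grav. 10 (1993), 1023--1038.

\bibitem[tH2]{tH2} G. 't Hooft, \emph{Canonical quantization of gravitating point particles in $2+1$ dimensions}, Class. Quantum Grav. 10 (1993), 1653--1664.

\bibitem[KS]{KS} K. Krasnov and J.-M. Schlenker, \emph{Minimal surfaces and particles in 3-manifolds}, Geom. Dedicata 126 (2007).

\bibitem[Mas]{Mas} H. Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982).

\bibitem[MS]{MS} H. Masur and J. Smillie, \emph{Hausdorff dimension of sets of nonergodic measured foliations}, Ann. of Math. 134 (1991).

\bibitem[MeSe]{MeSe} P. Menotti and D. Seminara, \emph{ADM approach to $2+1$ dimensional gravity coupled to particles}, Ann. Physics 279 (2000).

\bibitem[Mes]{Mess} G. Mess, \emph{Lorentz spacetimes of constant curvature}, Geom. Dedicata 126 (2007).

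\bibitem[Min]{Min} Y. Minsky, \emph{Harmonic maps, length, and energy in Teichm\"uller space}, J. Differential Geom. 35 (1992).

\bibitem[Mir]{Mir} M. Mirzakhani, \emph{Ergodic theory of the earthquake flow}, Int. Math. Res. Not. (2008).

\bibitem[Monc]{Mon} V. Moncrief, \emph{Reduction of the Einstein equations in $2+1$ dimensions to a Hamiltonian system over Teichm\"uller space}, J. Math. Phys. 30 (1989).

\bibitem[Mond]{Mond} P. Mondal, \emph{Big-bang limit of $2+1$ gravity and Thurston boundary of Teichm\"uller space}, arXiv:2002.03551.

\bibitem[Oss]{Oss} R. Osserman, \emph{On the inequality $\Delta u\geq f(u)$}, Pacific J. Math. 7 (1957).

\bibitem[Tro]{Tro} M. Troyanov, \emph{Prescribing curvature on compact surfaces with conical singularities}, Trans. Amer. Math. Soc. 324 (1991).

\bibitem[Vee]{Vee} W. Veech, \emph{The Teichm\"uller geodesic flow}, Ann. of Math. 124 (1986); \emph{Moduli spaces of quadratic differentials}, J. Analyse Math. 55 (1990).

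\bibitem[Wol]{Wol} M. Wolf, \emph{High energy degeneration of harmonic maps between surfaces and rays in Teichm\"uller space}, Topology 30 (1991).

\end{thebibliography}

\end{document}
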